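\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\inte}{\mathrm{int}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Perfect cloaking by a dielectric]{Perfect electromagnetic cloaking by an isotropic non-magnetic dielectric}
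\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given any countable set of frequencies, we construct a scalar permittivity $\eps\ge1$, independent of the frequency, such that the medium $(\eps,\mu=1)$ is a \emph{perfect} cloak for Maxwell's equations at each frequency of the set. The function $\eps-1$ is integrable and supported in a spherical shell. The fields have locally finite energy, and the hidden objects and sources are arbitrary. The same construction reproduces exactly the scattering by lossless anisotropic magnetic bodies, which may be chosen independently at each frequency. We also show that the set of frequencies cannot have positive measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Transformation optics produces a perfect cloak by pushing the vacuum forward under a map that opens a point into a ball. The idea is due to Greenleaf, Lassas, and Uhlmann \cite{GLU} for conductivities, and to Pendry, Schurig, and Smith \cite{PSS} and Leonhardt \cite{Leo} for waves. Rigorous treatments for Maxwell's equations are in \cite{GKLU,Weder}. The resulting media differ from ordinary dielectrics in three ways: they are anisotropic, they are magnetic, and their eigenvalues fall below the vacuum value, down to zero.

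Attempts to remove these features have come at the cost of exactness. Kohn, Shen, Vogelius, and Weinstein \cite{KSVW} open a ball of radius $\rho$ instead of a point. For Maxwell's equations this scheme was studied with a lossy layer by Bao, Liu, and Zou \cite{BLZ} and without one by Nguyen and Tran \cite{NT}. In \cite{NT} the visibility is of order $\rho^3$ for a fixed passive object. It deteriorates to $\rho^2$ or $\rho$ when sources are hidden, and the energy can blow up. Ghosh and Tarikere \cite{GT} obtain isotropic approximate cloaks by homogenization. The non-magnetic design of Cai et al.\ \cite{Cai} is anisotropic and has residual scattering. In the opposite direction, smooth isotropic media are determined by their scattering at one frequency \cite{CP,OPS}, so they cannot be invisible. Uniqueness was recently shown to fail for bounded measurable scalar conductivities \cite{OAI}. That result gives two indistinguishable media rather than a cloak.

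We show that a perfect cloak needs none of the three features. Our results can be summarized as follows.
\begin{enumerate}
\item[i)] A lossless, non-dispersive, isotropic, non-magnetic medium with $\eps\ge1$ can cloak all objects and sources exactly, at all frequencies of any prescribed countable set, for instance at all rational frequencies (Theorem~\ref{thm1}).
\item[ii)] Such a medium can imitate exactly any lossless anisotropic magnetic body, and a different one at each of these frequencies (Theorem~\ref{thm2}).
\item[iii)] No such medium, other than the vacuum, is invisible on a set of frequencies of positive measure (Theorem~\ref{thm3}).
\end{enumerate}
The medium consists of countably many disjoint thin closed wires in vacuum, each with a constant permittivity. It contains no conductor and no lossy layer. The price is that $\eps$ is unbounded, although $\|\eps-1\|_{L^1}$ is as small as we like. We do not decide whether bounded, uniformly positive $\eps$ and $\mu$ can give a perfect cloak, and we make no claim of robustness under errors in the tuning of the wires.

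Our construction uses no change of variables. The idea of assembling an arbitrary response from elementary nonlocal interactions carried by thin fibers is that of Camar-Eddine and Seppecher \cite{CS}, who proved a closure theorem for diffusion functionals. Milton and Seppecher \cite{MS} carried out part of this program formally for Maxwell's equations, using circuits with zero or infinite moduli. The logarithmic inductance and capacity of thin wires are classical; see \cite{BF,SW} for their role in homogenization. The new points here are an analysis of one resonant dielectric loop with polynomial dependence on its geometry, and an iteration in which the errors are cancelled exactly with finite total energy. Theorem~\ref{thm3} is a version, for unbounded coefficients, of the known causality obstruction to broadband cloaking \cite{Miller,CMW}.

\section{Statement of the main results}

Let $B_r$ be the open ball of radius $r$ centered at $0\in\R^3$. We call $\eps:\R^3\to[1,\infty)$ a \emph{dielectric} if $\eps-1$ is integrable and vanishes outside $B_2$. Suppose that $\eps=1$ in $B_1$. An \emph{object} is a pair $(\eps_0,\mu_0)$ of bounded measurable complex $3\times3$ matrices on $B_1$. The medium with the object is
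\[
(\eps_c,\mu_c)=(\eps_0,\mu_0)\ \text{ in }B_1,\qquad(\eps_c,\mu_c)=(\eps,1)\ \text{ in }\R^3\setminus B_1 .
\]
We consider, for $\omega>0$, the system
\begin{equation}\label{maxwell}
\curl E_c=i\omega\mu_cH_c,\qquad\curl H_c=-i\omega\eps_cE_c+J_{\ext}+J_{\inte}\qquad\text{in }\R^3 .
\end{equation}
Here $J_{\ext}\in L^2$ has compact support in $\R^3\setminus\bar B_2$, and $J_{\inte}\in L^2(B_1)$.

\begin{definition}\label{def}
Let $\mathcal W$ be the space of $\varphi\in H(\curl,\R^3)$ such that $\sqrt\eps\,\varphi\in L^2$. A \emph{finite energy solution} of \eqref{maxwell} is a pair $(E_c,H_c)\in\mathcal W_{\loc}\times L^2_{\loc}$ that satisfies the first equation almost everywhere and the second one when tested against every compactly supported $\varphi\in\mathcal W$. It is \emph{radiating} if it satisfies the Silver--M\"uller condition.
\end{definition}

Since $\eps\in L^1_{\loc}$, smooth test fields are allowed. A finite energy solution therefore satisfies \eqref{maxwell} in the sense of distributions in all of $\R^3$. We denote by $(E,H)$ the radiating field generated by $J_{\ext}$ in vacuum.

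\begin{theorem}\label{thm1}
Let $\cF\subset(0,\infty)$ be finite or countable and let $\eta>0$. There is a dielectric $\eps$, with $\supp(\eps-1)\subset B_2\setminus\bar B_1$ and $\|\eps-1\|_{L^1}<\eta$, such that the following holds for every $\omega\in\cF$, every object, and every $J_{\ext}$.
\begin{enumerate}
\item[i)] If $J_{\inte}=0$, then \eqref{maxwell} has a radiating finite energy solution with
\[
(E_c,H_c)=(E,H)\ \text{ in }\R^3\setminus B_2,\qquad(E_c,H_c)=(0,0)\ \text{ in }B_1 .
\]
\item[ii)] For any $J_{\inte}$, every radiating finite energy solution of \eqref{maxwell} equals $(E,H)$ in $\R^3\setminus B_2$.
\end{enumerate}
\end{theorem}

Existence is not asserted in ii), since the cloaked region may be resonant. In contrast with \cite{NT}, such a resonance has no effect outside.

By a \emph{body} we mean a pair of real, symmetric, uniformly elliptic, piecewise $C^1$ matrices on $B_1$, surrounded by vacuum. This is the class considered in \cite{NT}, for which the radiating problem is well posed.

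\begin{theorem}\label{thm2}
Let $\cF$ and $\eta$ be as above, and let a body $(\eps_\omega,\mu_\omega)$ be given for each $\omega\in\cF$. There is a single dielectric $\eps$, with $\|\eps-1\|_{L^1}<\eta$, that has the following property. For every $\omega\in\cF$ and every $J_{\ext}$, the medium $(\eps,1)$ has a radiating finite energy solution, and each such solution coincides in $\R^3\setminus B_2$ with the field generated by $J_{\ext}$ in the presence of $(\eps_\omega,\mu_\omega)$.
\end{theorem}

The set $\cF$ may be dense, but it cannot be large in measure.

\begin{theorem}\label{thm3}
Let $\eps$ be a dielectric. Suppose that, for every $\omega$ in a set of positive Lebesgue measure and every $J_{\ext}$, the medium $(\eps,1)$ has a finite energy solution equal to $(E,H)$ in $\R^3\setminus B_2$. Then $\eps=1$ almost everywhere.
\end{theorem}

Here is the idea behind Theorems~\ref{thm1} and \ref{thm2}. Consider a closed wire of radius $r$ along a curve $\gamma$, and set $\Lambda=\frac1{2\pi}\log\frac1r$. Near its lowest resonance, the wire adds to the response of the medium the term $t\oint_\gamma E\oint_\gamma E'$, where $t$ can be tuned to either sign. The error is of order $1/\Lambda$ and the stored energy is of order $t^2\Lambda+1/\Lambda$. At other frequencies the wire is almost invisible. Suitably wound wires therefore correct any defect of size $\delta$. With $\Lambda$ a large multiple of $1/\delta$, the defect is halved and the added energy is of order $\delta$. Each generation of wires must surround the previous ones, so the $k$th generation is confined to a thin layer. All constants then grow like a power of $k$, while the defect decays like $2^{-k}$.

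Section~\ref{sec-pre} contains the preliminaries, including the spectral analysis of a thin tube. Theorems~\ref{thm1} and \ref{thm2} are proved in Section~\ref{sec-main}, and Theorem~\ref{thm3} in Section~\ref{sec-opt}.

\section{Preliminaries}\label{sec-pre}

Fields are real unless otherwise stated, and $\la u,v\ra=\int u\cdot v$, without conjugation. A norm without subscript is the $L^2$ norm. Set $L_\omega=\curl\curl-\omega^2$. For a bounded open set $O$, let $\cS_\omega(O)$ be the closed subspace of $L^2(O)^3$ on which $L_\omega h=0$. The components of such an $h$ solve the Helmholtz equation. Hence, if $d\le1$ and $B(x,d)\subset O$,
\begin{equation}\label{interior}
|\nabla^jh(x)|\le C_{\omega,j}\,d^{-3/2-j}\|h\|_{L^2(O)}.
\end{equation}
We write $\|K\|_O$ for the norm of a bilinear form $K$ on $\cS_\omega(O)$. It does not increase when $O$ is enlarged.

For each $\omega\in\cF$ we fix a real number $c_\omega$; the choice matters only in the proof of Theorem~\ref{thm2}. For compactly supported $P$, set
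\[
G_\omega(x)=\frac{\cos\omega|x|+c_\omega\sin\omega|x|}{4\pi|x|},\qquad\cG_\omega P=G_\omega*P+\omega^{-2}\nabla\dive G_\omega*P .
\]
The operator $\cG_\omega$ is real and symmetric, and $L_\omega\cG_\omega P=P=\cG_\omega L_\omega P$. The radiating operator $\cG_\omega^+$ is defined in the same way from $e^{i\omega|x|}/(4\pi|x|)$. We often drop the index $\omega$.

Let $G_0=1/(4\pi|x|)$ and let $\Pi$ be the orthogonal projection of $L^2(\R^3)^3$ onto gradients. Expanding $G_\omega$ at the origin gives
\begin{equation}\label{split}
\cG_\omega=-\omega^{-2}\Pi+\mathcal O+\mathcal R_\omega .
\end{equation}
Here $\mathcal R_\omega$ has a locally bounded kernel, and $\mathcal O$ has kernel $(\mathrm{Id}+x\otimes x/|x|^2)/(8\pi|x|)$. The symbol of $\mathcal O$ is $|\xi|^{-2}(\mathrm{Id}-\xi\otimes\xi/|\xi|^2)$, so
\begin{equation}\label{oseen}
\la\mathcal OP,P\ra\le\|P\|_{-1}^2:=\la G_0*P,P\ra=\sup\big\{\la P,u\ra^2:\ u\in C_c^\infty(\R^3)^3,\ \|\nabla u\|\le1\big\}.
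\end{equation}

For a smooth cut-off function $\theta$, we use the antisymmetric form
\[
W_\theta(u,v)=\la[L,\theta]u,v\ra=\int\nabla\theta\cdot(u\times\curl v-v\times\curl u).
\]

\begin{lemma}\label{lem-W}
Let $\theta\in C_c^\infty(\R^3)$ equal $1$ near the supports of $P,P'\in L^2$, and let $Lg=Lg'=0$ near $\supp\theta$. Then
\[
W_\theta(g+\cG P,\,g'+\cG P')=\la P',g\ra-\la P,g'\ra .
\]
\end{lemma}

\begin{proof}
We have $W_\theta(g,g')=\la L(\theta g),g'\ra=0$. Since $[L,\theta]\cG P=L(\theta\cG P)-P$, we obtain $W_\theta(\cG P,g')=-\la P,g'\ra$ and $W_\theta(\cG P,\cG P')=\la\theta\cG P-\cG P,P'\ra=0$. The remaining term follows by antisymmetry.
\end{proof}

A \emph{wire} is a tube around a closed curve, together with a positive constant value of $\eps-1$ in it. A \emph{structure} in $O\subset B_2$ is a finite family of wires whose closures are pairwise disjoint and contained in $O$. Let $D$ be their union and let $\chi=\eps-1$. The structure is \emph{admissible} if, for every $\omega\in\cF$, the symmetric operator
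\[
(\omega^2\chi)^{-1}-\cG_\omega\quad\text{on }L^2(D)^3
\]
has a bounded inverse $T_\omega$. The empty structure is admissible, with $T_\omega=0$. For $g\in\cS_\omega(O)$, we extend $T_\omega g$ by zero and set
\[
U_\omega g=g+\cG_\omega T_\omega g,\qquad\text{so that}\qquad L_\omega U_\omega g=T_\omega g=\omega^2\chi\,U_\omega g .
\]
We identify $T_\omega$ with the symmetric form $\la T_\omega g,g'\ra$ on $\cS_\omega(O)$. Energy is measured by
\[
\|P\|_*=\|\chi^{-1/2}P\|_{L^2(D)}+\|\cG P\|_{H(\curl,B_3)},\qquad N_O(T)=\sup\big\{\|Tg\|_*:\ g\in\cS_\omega(O),\ \|g\|\le1\big\}.
\]
Both $\|T\|_O$ and $N_O(T)$ are finite for an admissible structure. Block elimination gives the following fact.

\begin{lemma}\label{lem-add}
Add a wire $(D',\chi')$ to an admissible structure. If $(\omega^2\chi')^{-1}-\cG-\cG T\cG$ has a bounded inverse $S$ on $L^2(D')^3$, then the inverse $T^+$ for the enlarged structure exists at $\omega$, and
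\[
T^+g-Tg=(1+T\cG)SUg,\qquad\la(T^+-T)g,g'\ra=\la SUg,Ug'\ra .
\]
\end{lemma}

\noindent\textbf{Convention on constants.} The remaining lemmas of this section and Lemmas~\ref{lem-tune} and \ref{lem-steer} involve a finite set $F\subset\cF$ and a number $m\ge2$. In them, $C$ denotes a positive number not exceeding $C_Fm^p$, where $p$ is an \emph{absolute} constant and $C_F$ depends only on $F$ and $(c_\nu)_{\nu\in F}$. A term $O(X)$ is bounded by $CX$.

\medskip
An \emph{$m$-loop} is a smooth curve $\gamma:\R/\ell\Z\to B_3$, parametrized by arc length, such that
\[
1/m\le\ell\le m,\qquad|\gamma''|\le m,\qquad|\gamma(s)-\gamma(s')|\ge|s-s'|/m ,
\]
where $|s-s'|$ is the periodic distance. We set $\kappa_n=2\pi n/\ell$. The next lemma approximates a magnetization by a single coil.

\begin{lemma}\label{lem-loop}
Let $\omega\in F$. Let $Y\subset B_2$ be compact and connected, and let $Y_m$ be its $1/m$-neighborhood. Let $M$ be a vector field supported in $Y$ with $\|M\|_{C^1}\le m$. There are a $C$-loop $\gamma\subset Y_{2m}$ and a number $\lambda\in[1/C,1]$ such that
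\begin{equation}\label{coil}
\Big|\lambda\oint_\gamma u-\la M,\curl u\ra\Big|\le\frac1m\|u\|_{C^2(Y_m)}\quad\text{for all }u\in C^2(Y_m)^3,
\end{equation}
and
\begin{equation}\label{nonres}
|\kappa_n^2+\omega^2-\nu^2|\ge1/C\quad\text{for all }n\in\Z,\ \nu\in F\setminus\{\omega\}.
\end{equation}
\end{lemma}

\begin{proof}
Take the closed cubes $Q$ of a grid of mesh $\sigma$ that meet $Y$. Their edges form a connected graph. Consider a closed walk that traverses each edge of a spanning tree once in each direction. Along this walk every field has zero circulation.

Let $x_Q$ be the lower corner of $Q$. At a visit to $x_Q$ insert, for $i=1,2,3$, $\lfloor M_i(x_Q)/\sigma\rfloor$ turns around the face of $Q$ through $x_Q$ with normal $e_i$. A negative number means the opposite orientation. By Stokes' theorem, $\sigma^2$ times the circulation of $u$ along the new walk equals
\[
\sum_{Q,i}\sigma^3\big(M_i(x_Q)+O(\sigma)\big)\big((\curl u)_i(x_Q)+O(\sigma\|u\|_{C^2})\big)=\la M,\curl u\ra+O(\sigma\|u\|_{C^2}).
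\]
For a suitable $\sigma=1/C$, the walk lies in $Y_{4m}$ and satisfies \eqref{coil} with $\lambda=\sigma^2$ and half the error. It has $n_0\le C$ vertices, counted with repetition. There is $\sigma'=1/C$ such that the three modifications below, each of size at most $\sigma'$, keep it in $Y_{2m}$ and preserve \eqref{coil}.

First move the vertices one after another by at most $\sigma'$, so that each is at distance at least $\beta$ from the affine span of any three or fewer earlier ones. Comparing volumes shows that this is possible with $\beta=c\sigma'/n_0^3$, where $c$ is absolute. Any four vertices now span a volume of at least $\beta^3/6$. Hence the lengths of the edges, the sines of the angles, and the distances between non-adjacent edges are all at least $1/C$.

Next mollify the arc length parametrization of the polygon at a small enough scale $1/C$. The chord--arc bound persists. For distant parameters this is clear. For nearby ones, it holds because the velocity has a component of at least $1/C$ along the sum of the unit directions of two consecutive edges. After reparametrization we obtain a $C$-loop.

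Finally dilate the loop by a factor in $[1,1+\sigma'/3]$. The length $\ell$ then sweeps an interval of size at least $1/C$. We may therefore choose the factor so that $\ell\sqrt{\nu^2-\omega^2}/(2\pi)$ is at distance at least $1/C$ from $\Z$ for all $\nu\in F$ with $\nu>\omega$. This gives \eqref{nonres}, which is trivial for $\nu<\omega$.
\end{proof}

We now study a thin tube around an $m$-loop $\gamma$. Let $\tau=\gamma'$. For a suitable $d=1/C$, each point at distance less than $d$ from $\gamma$ is uniquely of the form $x=\gamma(s)+y$ with $y\perp\tau(s)$ and $|y|<d$. Moreover,
\[
dx=j\,dy\,ds,\qquad\nabla s=\tau/j,\qquad j=1-y\cdot\gamma''(s)\in[1/2,2].
\]
Set
\[
D=\{|y|<r\},\qquad a=\pi r^2,\qquad\Lambda=\frac1{2\pi}\log\frac1r .
\]
We always assume $\Lambda\ge C$ for a large enough $C$. We give $L^2(D)^3$ the scalar product $(P,P')_D=a\la P,P'\ra$, with norm $|P|_D$. To $P$ we associate the longitudinal current
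\[
I(s)=\int_{|y|<r}P\cdot\tau\,j\,dy=\sum_{n\in\Z}I_ne_n(s),\qquad e_n(s)=\ell^{-1/2}e^{i\kappa_ns}.
\]
Since $\int j\,dy=a$, the map $P\mapsto I\tau/a$ is an orthogonal projection, and $\|I\|\le|P|_D$. Also $\|P\|_{L^1}\le\ell^{1/2}|P|_D$.

For $f$ Lipschitz on $D$ and $x\in D$, we have
\begin{equation}\label{log}
\frac1a\int_DG_0(x-z)f(z)\,dz=\Lambda f(x)+O\big(\|f\|_{\mathrm{Lip}}+\|f\|_\infty\big).
\end{equation}
Indeed, the contribution of $f(z)-f(x)$ is bounded. For $f=1$, let $s,s'$ be the parameters of $x,z$. The ranges $|s-s'|\le Cr$ and $|s-s'|\ge d$ contribute $O(1)$. In between, $|x-z|=|s-s'|+O(r+|s-s'|^2)$, which gives $\Lambda+O(1)$. By Schur's test, \eqref{log} implies
\begin{equation}\label{schur}
\|P\|_{-1}^2\le(\Lambda+C)|P|_D^2 .
\end{equation}
Finally, $\frac{d}{ds}\int_{|y|<r}f\,dy=\int_{|y|<r}\tau\cdot\nabla f\,j\,dy$ for smooth $f$. Hence, in the sense of distributions in $\R^3$,
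\begin{equation}\label{div}
\dive\big(1_DI\tau/a\big)=1_DI'/(aj).
\end{equation}

\begin{lemma}\label{lem-spec}
Let $\nu\in F$, and let $\cB$ be a symmetric operator on $L^2(D)^3$ whose kernel is bounded by $m$. Set $q(P,P')=-\la(\cG_\nu+\cB)P,P'\ra$ and $b_n=\min(\kappa_n^2/\nu^2,1)$. Then
\begin{equation}\label{lower}
q(P,P)\ge\Lambda\sum_n(b_n-1)|I_n|^2-C\Lambda^{1/2}|P|_D^2 .
\end{equation}
Let $Q$ be the operator of $q$ with respect to $(\cdot,\cdot)_D$. Every point of the spectrum of $Q$ below $-C\Lambda^{1/2}$ is within $C\Lambda^{1/2}$ of some $\Lambda(\kappa_n^2/\nu^2-1)$.
\end{lemma}

\begin{proof}
By \eqref{split} and \eqref{oseen},
\begin{equation}\label{q0}
q(P,P)\ge\nu^{-2}\|\Pi P\|^2-\|P\|_{-1}^2-C|P|_D^2 .
\end{equation}

\emph{Step 1: the electric term.} Set $\Sigma=\nu^2\Lambda\sum b_n|I_n|^2$. As $b_0=0$, there is a periodic $\psi$ of mean zero with $\psi'=\nu^2\Lambda\sum b_nI_ne_n$. Since $b_n\le\kappa_n^2/\nu^2$, we have $\|\psi\|^2\le\Lambda\Sigma$. Also $\|\psi'\|\le C\Lambda|P|_D$.

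Let $\phi=\psi(s)\zeta(|y|)$, where $\zeta=1$ on $[0,r]$, $\zeta(\varrho)=\log(d/\varrho)/\log(d/r)$ on $[r,d]$, and $\zeta=0$ beyond. Then
\[
\|\nabla\phi\|^2\le\frac{2\pi}{\log(d/r)}\|\psi\|^2+\frac C{\Lambda^2}\|\psi'\|^2\le\Sigma+C|P|_D^2,
\]
and
\[
\la P,\nabla\phi\ra=\int\psi'I\,ds+O\big(r\|\psi'\|\,|P|_D\big)=\Sigma+O(|P|_D^2).
\]
Therefore
\begin{equation}\label{elec}
\|\Pi P\|^2\ge2\la P,\nabla\phi\ra-\|\nabla\phi\|^2\ge\Sigma-C|P|_D^2 .
\end{equation}

\emph{Step 2: the magnetic term.} Let $u\in C_c^\infty(\R^3)^3$ with $\|\nabla u\|\le1$, and set $\bar u(s)=a^{-1}\int_{|y|<r}u\,dy$. Then
\[
\|u-\bar u\|_{L^2(D)}\le Cr,\qquad\|\bar u'\|_{L^2(ds)}\le C/r,\qquad\|\bar u\|_{L^2(ds)}^2\le\Lambda+C .
\]
The first bound is Poincar\'e's inequality on the cross-sections. The second follows by differentiation and Cauchy--Schwarz. The third follows from \eqref{schur} and the identity $\int\bar u\cdot w\,ds=\la u,1_Dw/(aj)\ra$ for $w=w(s)$.

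Write $\bar u=(\bar u\cdot\tau)\tau+\bar u^\perp$. Let $\phi=\theta(|y|/r)\,y\cdot\bar u(s)$, where $\theta$ is a cut-off equal to $1$ on $[0,1]$ and to $0$ beyond $2$. In $D$ we have $\nabla\phi=\bar u^\perp+O(r|\bar u|+r|\bar u'|)$. Thus
\[
\|\nabla\phi-\bar u^\perp\|_{L^2(D)}\le Cr,\qquad\|\nabla\phi\|_{L^2(\R^3)}\le Cr\Lambda^{1/2}.
\]
Since $r\|P\|\le|P|_D$, we obtain
\[
\la P,u\ra=\int I\,\bar u\cdot\tau\,ds+\la\Pi P,\nabla\phi\ra+O(|P|_D).
\]
Hence $\|P\|_{-1}\le\Lambda^{1/2}\|I\|+C|P|_D+Cr\Lambda^{1/2}\|\Pi P\|$. As $r=e^{-2\pi\Lambda}$, squaring gives
\begin{equation}\label{magn}
\|P\|_{-1}^2\le\Lambda\|I\|^2+C\Lambda^{1/2}|P|_D^2+(\nu^2\Lambda)^{-1}\|\Pi P\|^2 .
\end{equation}
Combining \eqref{q0}, \eqref{elec}, and \eqref{magn} yields \eqref{lower}.

\emph{Step 3: the spectrum.} Let $\mathcal Y$ be the space of fields $I\tau/a$ with $I_n=0$ for $|\kappa_n|\ge\nu$. Its dimension is at most $C$. On $\mathcal Y$, \eqref{log} and \eqref{div} give
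\[
q(P,P)=\nu^{-2}\la G_\nu*\dive P,\dive P\ra-\la G_\nu*P,P\ra+O(|P|_D^2)=\Lambda\sum(b_n-1)|I_n|^2+O(|P|_D^2).
\]
By this and \eqref{lower}, the first $\dim\mathcal Y$ min--max values of $Q$ are within $C\Lambda^{1/2}$ of the numbers $\Lambda(b_n-1)$, $|\kappa_n|<\nu$. The next one is at least $-C\Lambda^{1/2}$. The conclusion follows.
\end{proof}

\section{Proofs of the main results}\label{sec-main}

\subsection{Three lemmas on wire structures}

The first lemma tunes one wire in the presence of a background. We keep the notation of Lemma~\ref{lem-spec}.

\begin{lemma}\label{lem-tune}
Let $\omega\in F$ and $0<|t|\le m$. Let $\gamma$ be an $m$-loop that satisfies \eqref{nonres} with $1/m$ on the right. For $\nu\in F$, let $\cB_\nu$ be a symmetric operator whose kernel is bounded by $m$. Set $t_\omega=t$, and $t_\nu=0$ for $\nu\ne\omega$.

If $\Lambda\ge C(1+|t|^{-1})$, then the following holds for all constants $\chi$ in a nonempty open interval. We have $\chi|D|\le C/\Lambda$. For each $\nu\in F$, the operator $(\nu^2\chi)^{-1}-\cG_\nu-\cB_\nu$ has a bounded inverse $S_\nu$ on $L^2(D)^3$, and
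\begin{gather}
\Big|\la S_\nu f,f'\ra-t_\nu\oint_\gamma f\oint_\gamma f'\Big|\le\frac C\Lambda\|f\|_{C^1(D)}\|f'\|_{C^1(D)},\label{S1}\\
\|S_\nu f\|_{L^1}+\|S_\nu f\|_*\le C\big(|t_\nu|\Lambda^{1/2}+\Lambda^{-1/2}\big)\|f\|_{L^\infty(D)}.\label{S2}
\end{gather}
\end{lemma}

\begin{proof}
By continuity of the inverse, it suffices to find one such $\chi$. Set $Z=(\omega^2\chi a)^{-1}$. The equation $P=S_\nu f$ reads
\begin{equation}\label{weak}
\mathfrak b_\nu(P,P'):=\frac{\omega^2}{\nu^2}Z\,(P,P')_D+q_\nu(P,P')=\la f,P'\ra\quad\text{for all }P'.
\end{equation}
The functional on the right has norm at most $C\|f\|_\infty$.

\emph{Step 1: $\nu=\omega$.} Let $P_0=\tau/a$, so that $|P_0|_D^2=\ell$. Its orthogonal complement is $X=\{I_0=0\}$. Suppose that $|Z-\Lambda|\le b_1\Lambda/4$, and note that $b_1\ge1/C$. By \eqref{lower}, for $P\in X$,
\[
\mathfrak b_\omega(P,P)\ge\big(Z-\Lambda+b_1\Lambda-C\Lambda^{1/2}\big)|P|_D^2\ge\Lambda|P|_D^2/C .
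\]
By \eqref{div}, $\dive P_0=0$. So \eqref{log} gives $(\cG_\omega+\cB_\omega)P_0=\Lambda\tau+O(1)$ in $D$, and therefore
\[
\mathfrak b_\omega(P_0,P)=(Z-\Lambda)(P_0,P)_D+O(|P|_D)\quad\text{for all }P .
\]
Let $P_1\in P_0+X$ be $\mathfrak b_\omega$-orthogonal to $X$. The last two displays imply
\[
|P_1-P_0|_D\le C/\Lambda,\qquad\mathfrak b_\omega(P_1,P_1)=\ell(Z-\Lambda)+O(1).
\]
The latter quantity is continuous in $Z$. We can thus choose $Z$ so that
\begin{equation}\label{Z}
\mathfrak b_\omega(P_1,P_1)=1/t,\qquad|Z-\Lambda|\le C(1+|t|^{-1}).
\end{equation}
Then $\chi|D|=\ell/(\omega^2Z)\le C/\Lambda$. Moreover, \eqref{weak} has the unique solution
\[
P=t\la f,P_1\ra P_1+P_2,\qquad P_2\in X,\quad|P_2|_D\le C\|f\|_\infty/\Lambda .
\]
Since $\la f,P_0\ra=\oint_\gamma f+O(r\|f\|_{C^1})$, this proves \eqref{S1}.

\emph{Step 2: $\nu\neq\omega$.} By \eqref{nonres}, the number $-\Lambda\omega^2/\nu^2$ is at distance at least $\Lambda/C$ from $0$ and from all $\Lambda(\kappa_n^2/\nu^2-1)$. By Lemma~\ref{lem-spec} and \eqref{Z}, the number $-Z\omega^2/\nu^2$ is then at distance at least $\Lambda/C$ from the spectrum of $Q$, provided the constant in the hypothesis on $\Lambda$ is large enough. So \eqref{weak} is uniquely solvable and $|P|_D\le C\|f\|_\infty/\Lambda$, which gives \eqref{S1}.

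\emph{Step 3: the energy.} In both cases $|P|_D\le C(|t_\nu|+\Lambda^{-1})\|f\|_\infty$. We have $\|\chi^{-1/2}P\|^2=\omega^2Z|P|_D^2\le C\Lambda|P|_D^2$. Taking $P'=P$ in \eqref{weak} and using \eqref{q0} and \eqref{schur}, we get
\[
\|\Pi P\|^2\le C\big(\Lambda|P|_D^2+\|f\|_\infty|P|_D\big).
\]
By \eqref{split} and the identity $\curl\cG_\nu P=\curl G_\nu*P$, we also have
\[
\|\cG_\nu P\|_{H(\curl,B_3)}\le C\big(\|\Pi P\|+\|P\|_{-1}+\|P\|_{L^1}\big).
\]
Together with \eqref{schur}, these bounds give \eqref{S2}.
\end{proof}

A wire has to reach both sides of the cloak, so we leave a narrowing tunnel through it. With $x=(x',x_3)$, define
\[
\Omega_\rho=\{\tfrac54-\rho<|x|<\tfrac74+\rho\},\qquad O_\rho=\Omega_\rho\setminus\{x_3\ge0,\ |x'|\le(\tfrac18-\rho)^4\},\qquad\Omega=\Omega_{1/8}.
\]
For $0\le\rho<\rho'<1/8$, the set $\bar O_{\rho'}\setminus O_\rho$ is connected, and $\operatorname{dist}(O_\rho,\R^3\setminus O_{\rho'})\ge(\rho'-\rho)^4$.

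The second lemma changes the response at one frequency in a prescribed way and leaves the others almost unchanged.

\begin{lemma}\label{lem-steer}
Let $\omega\in F$, $0\le\rho<\rho'<1/8$, and $0<\delta\le1$. Consider an admissible structure in $O_\rho$ and a bounded symmetric form $R$ on $\cS_\omega(O_\rho)$. Let $m\ge2$ be an upper bound for
\[
(\rho'-\rho)^{-1},\qquad\|R\|_{O_\rho}/\delta,\qquad\|T_\nu\|_{O_\rho}\ \ (\nu\in F).
\]
One can add finitely many wires to obtain an admissible structure in $O_{\rho'}$ such that $\|\chi^+-\chi\|_{L^1}\le\delta$ and, for $\nu\in F$,
\begin{gather}
\|T_\nu^+-T_\nu-R_\nu\|_{O_{\rho'}}\le\delta,\label{st1}\\
N_{O_{\rho'}}(T_\nu^+-T_\nu)\le(e^{\beta_\nu}-1)\big(1+N_{O_\rho}(T_\nu)\big).\label{st2}
\end{gather}
Here $R_\omega=R$ and $\beta_\omega=C\delta^{1/2}$, while $R_\nu=0$ and $\beta_\nu=\delta^{1/2}$ for $\nu\ne\omega$.
\end{lemma}

\begin{proof}
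\emph{Step 1: reduction to finite rank.} Let $\bar\rho=(\rho+\rho')/2$. Consider the $g\in\cS_\omega(O_{\bar\rho})$ that vanish at those nodes of a grid of mesh $1/C$ that are close to $O_\rho$. They form a subspace of codimension at most $C$. If the grid is fine enough, \eqref{interior} gives $\|g\|_{L^2(O_\rho)}^2\le\|g\|^2/(2m)$ on this subspace, and hence $|R(g,g)|\le\delta\|g\|^2/2$. By the spectral theorem, there are $n\le C$ orthonormal $w_i\in\cS_\omega(O_{\bar\rho})$ and numbers $t_i$ such that
\[
\Big\|R-\sum_{i=1}^nt_i\,w_i\otimes w_i\Big\|_{O_{\bar\rho}}\le\frac\delta2,\qquad\frac\delta2<|t_i|\le m\delta .
\]
Divide $[\bar\rho,\rho']$ into $n$ equal intervals. In the $i$th interval $[\sigma,\sigma']$ we shall add one wire in $O_{\sigma'}\setminus\bar O_\sigma$. It will change $T_\omega$ by $t_iw_i\otimes w_i$, and the other $T_\nu$ by $0$, up to errors of norm at most $\delta/(2n)$ on $O_{\sigma'}$. This gives \eqref{st1}. It also keeps $\|T_\nu\|_{O_\sigma}\le3m$ at every step, so the constants below do not depend on $i$.

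\emph{Step 2: choice of the curve.} Let $T_\nu$ and $U_\nu$ refer to the current structure, which lies in $O_\sigma$. Let $\sigma_1<\sigma_2$ trisect $[\sigma,\sigma']$ and set $Y=\bar O_{\sigma_2}\setminus O_{\sigma_1}$. Let $Y'$ be a $1/C$-neighborhood of $Y$ that is at distance at least $1/C$ from $O_\sigma$ and from $\R^3\setminus O_{\sigma'}$.

For $x\in Y'$, the columns of the kernel $\cG_\nu(\cdot-x)$ and their $x$-derivatives of order at most two belong to $\cS_\nu(O_\sigma)$, with norms at most $C$. Hence the kernel of $\cB_\nu=\cG_\nu T_\nu\cG_\nu$ is bounded by $C$ on $Y'\times Y'$, and
\begin{equation}\label{Ug}
\|U_\nu g\|_{C^2(Y')}\le C\|g\|\quad\text{for }g\in\cS_\nu(O_{\sigma'}).
\end{equation}
Choose a cut-off $\theta$ equal to $1$ on $O_{\sigma_1}$ and to $0$ outside $O_{\sigma_2}$, with $\|\theta\|_{C^4}\le C$. Extend $w_i$ by zero and set
\[
M=-\omega^{-2}\curl\big([L_\omega,\theta]\cG_\omega w_i\big).
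\]
Then $M$ is supported in $Y$ and $\|M\|_{C^1}\le C$. Since $U_\omega g=\omega^{-2}\curl\curl U_\omega g$ in $Y'$, Lemma~\ref{lem-W} gives
\[
\la M,\curl U_\omega g\ra=-W_\theta(\cG_\omega w_i,\,g+\cG_\omega T_\omega g)=\la w_i,g\ra .
\]
Apply Lemma~\ref{lem-loop} with a large enough $C$ in place of $m$, and use \eqref{Ug}. We obtain a $C$-loop $\gamma$ that satisfies \eqref{nonres} and is at distance at least $1/C$ from $\R^3\setminus Y'$, and a number $\lambda\in[1/C,1]$, such that
\begin{equation}\label{approx}
\Big|\lambda\oint_\gamma U_\omega g-\la w_i,g\ra\Big|\le\frac{\|g\|}{12\,mn}\quad\text{for }g\in\cS_\omega(O_{\sigma'}).
\end{equation}

\emph{Step 3: choice of the wire.} Apply Lemma~\ref{lem-tune} with $t=\lambda^2t_i$, so that $\delta/C\le|t|\le C\delta$. Take $\Lambda=C_1/\delta$, where $C_1$ is of the form $C_Fm^p$ and is chosen last.

For each $\nu\in\cF$, \eqref{split} shows that $-\cG_\nu-\cB_\nu$ is the sum of a nonnegative operator and a compact operator on the new tube. So $(\nu^2\chi)^{-1}-\cG_\nu-\cB_\nu$ fails to be invertible for only countably many $\chi>0$. We choose $\chi$ in the interval of Lemma~\ref{lem-tune} and outside all these exceptional sets. By Lemma~\ref{lem-add}, the new structure is admissible.

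By Lemma~\ref{lem-add}, \eqref{S1}, \eqref{Ug}, and \eqref{approx}, the error in $T_\nu$ is at most $\delta/(4n)+C/\Lambda$. If $C_1$ is large, this is at most $\delta/(2n)$, and the new wire adds at most $\delta/n$ to $\|\chi\|_{L^1}$.

The current changes by $P+T_\nu\cG_\nu P$, where $P=S_\nu U_\nu g$. We have $\cG_\nu P\in\cS_\nu(O_\sigma)$, with norm at most $C\|P\|_{L^1}$. By \eqref{S2}, the $N_{O_{\sigma'}}$-norm of the change is therefore at most
\[
C\big(|t_\nu|\Lambda^{1/2}+\Lambda^{-1/2}\big)\big(1+N_{O_\sigma}(T_\nu)\big).
\]
For $\nu\ne\omega$, the first factor is at most $\delta^{1/2}/n$ if $C_1$ is large. For $\nu=\omega$, it is then at most $C\delta^{1/2}$. Estimates of the form \eqref{st2} compose by adding the exponents, so \eqref{st2} follows.
\end{proof}

From now on, set $\rho_k=\frac18(1-\frac1k)$ and $O^k=O_{\rho_k}$, $\Omega^k=\Omega_{\rho_k}$. The third lemma closes the tunnel.

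\begin{lemma}\label{lem-target}
Let $K$ be a bounded symmetric form on $\cS_\omega(\Omega_0)$. There are a constant $A$ and symmetric forms $T_k^*$ such that $T_k^*$ and $T_{k+1}^*$ are defined on $\cS_\omega(O^k)$ and satisfy
\[
\|T_k^*\|_{O^k},\ \|T_{k+1}^*\|_{O^k}\le A,\qquad\|T_{k+1}^*-T_k^*\|_{O^k}\le A2^{-k},\qquad\lim_{k\to\infty}\|T_k^*-K\|_\Omega=0 .
\]
\end{lemma}

\begin{proof}
The set $\Omega^k\setminus O^k$ has volume at most a constant times $k^{-8}$. By \eqref{interior}, there is $k_0$ such that, for $k\ge k_0$ and $h\in\cS_\omega(\Omega^{k+1})$,
\[
\|h\|_{L^2(\Omega^k\setminus O^k)}\le C_\omega k^{-4}k^3\|h\|\le\|h\|/4 .
\]
Set $K_{k_0}=K$. Given a symmetric form $K_k$ on $\cS_\omega(\Omega^k)$, extend it to $L^2(\Omega^k)^3$ by orthogonal projection. Define
\[
R_k(g,g')=K_k(1_{O^k}g,1_{O^k}g')\ \text{ on }\cS_\omega(O^k),\qquad K_{k+1}=K_k-R_k\ \text{ on }\cS_\omega(\Omega^{k+1}).
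\]
Then $\|R_k\|_{O^k}\le\|K_k\|_{\Omega^k}$ and $\|K_{k+1}\|_{\Omega^{k+1}}\le\frac12\|K_k\|_{\Omega^k}$. The forms $T_k^*=\sum_{k_0\le i<k}R_i$ have the required properties.
\end{proof}

\subsection{Exact realization of a prescribed response}

Both Theorem~\ref{thm1} and Theorem~\ref{thm2} follow from the next result.

\begin{proposition}\label{prop}
For each $\omega\in\cF$, let $K_\omega$ be a bounded symmetric form on $\cS_\omega(\Omega_0)$, and let $\eta>0$. There is a dielectric $\eps$, with $\supp(\eps-1)\subset\bar\Omega$ and $\|\eps-1\|_{L^1}<\eta$, that has the following property. Let $\omega\in\cF$, and let $L_\omega h=0$ in an open set $\mathcal U\supset\bar\Omega$. Then there is $P\in L^1$, supported in $\bar\Omega$, such that $E_h=h+\cG_\omega P$ is locally in $\mathcal W$ and satisfies
\begin{gather}
\int\curl E_h\cdot\curl\varphi-\omega^2\eps E_h\cdot\varphi=0\quad\text{for }\varphi\in\mathcal W\text{ with compact support in }\mathcal U,\label{sol}\\
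\la P,h'\ra=K_\omega(h,h')\quad\text{whenever }L_\omega h'=0\text{ near }\bar\Omega .\label{resp}
\end{gather}
\end{proposition}

\begin{proof}
Let $T_{k,\omega}^*$ and $A_\omega$ be given by Lemma~\ref{lem-target}. Write the constant of Lemma~\ref{lem-steer} as $C_Fm^p$, and fix $k_1$ with $2^{-k_1}<\eta$.

Choose finite sets $F_k$, $k\ge k_1$, that increase to $\cF$, with $F_{k_1}=\emptyset$ and at most one new element at each step. We let them grow so slowly that
\[
\#F_k\le k,\qquad C_{F_k}\le k,\qquad A_\nu\le k\quad\text{for }\nu\in F_k
\]
whenever $F_k\neq\emptyset$. Starting from the empty structure, we construct an increasing sequence of admissible structures in $O^k$ such that
\begin{equation}\label{ind}
\|T_{k,\nu}-T_{k,\nu}^*\|_{O^k}\le2^{-k}\quad\text{for }\nu\in F_k .
\end{equation}

\emph{The induction step.} Set $\delta_k=2^{-k-1}/(k+1)$ and divide $[\rho_k,\rho_{k+1}]$ into $k+1$ equal intervals. For each $\omega\in F_k$ in turn, apply Lemma~\ref{lem-steer} in the next free interval, with
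\[
F=F_k,\qquad\delta=\delta_k,\qquad R=T_{k+1,\omega}^*-T_\omega,
\]
where $T_\omega$ refers to the current structure. In these applications $\|R\|\le(k+2)2^{-k}$ and $\|T_\nu\|\le k+1$. We may therefore take $m=100k^3$.

If $F_{k+1}$ has a new element $\omega$, apply the lemma once more for this $\omega$, with $F=F_{k+1}$ and the same choice of $\delta$ and $R$. Now $m$ is finite but not controlled. This does no harm at the frequencies of $F_k$, because the bounds \eqref{st1} and \eqref{st2} for $\nu\neq\omega$ do not involve $m$.

After these at most $k+1$ applications, \eqref{ind} holds for $k+1$. The norm $\|\chi\|_{L^1}$ has grown by at most $2^{-k-1}$.

\emph{Passage to the limit.} Let $\chi=\eps-1$ be given by the union of all the wires. Then $\|\chi\|_{L^1}\le2^{-k_1}<\eta$. Fix $\omega\in\cF$, and drop it from the notation. For all $k$ with $\omega\in F_k$, \eqref{st2} gives
\[
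N_{O^{k+1}}(T_{k+1}-T_k)\le(e^{\beta_k}-1)\big(1+N_{O^k}(T_k)\big),\qquad\beta_k=\big(k(100k^3)^p+k\big)\delta_k^{1/2}.
\]
Since $\sum\beta_k<\infty$, the numbers $N_{O^k}(T_k)$ are bounded, and $P_k=T_kh$ is a Cauchy sequence for $\|\cdot\|_*$.

Thus $\chi^{-1/2}P_k$ converges to some $\chi^{-1/2}P$ in $L^2(\{\chi>0\})$. As $\chi\in L^1$, it follows that $P_k\to P$ in $L^1$. Moreover $\cG P_k\to\cG P$ in $H_{\loc}(\curl)$. On any fixed wire, $P_k=\omega^2\chi(h+\cG P_k)$ for large $k$. Hence $P=\omega^2\chi E_h$, and $\chi^{1/2}E_h\in L^2$.

For $\varphi$ as in \eqref{sol}, the field $E_k=h+\cG P_k$ satisfies
\[
\int\curl E_k\cdot\curl\varphi-\omega^2E_k\cdot\varphi=\la\chi^{-1/2}P_k,\chi^{1/2}\varphi\ra .
\]
Letting $k\to\infty$ gives \eqref{sol}. Finally, \eqref{resp} follows from \eqref{ind} and Lemma~\ref{lem-target}.
\end{proof}

The proposition extends to complex $h$ and $h'$ by linearity. Taking for $h'$ the columns of $\cG(\cdot-x)$, we see that \eqref{resp} determines $\cG P(x)$ for $x\notin\bar\Omega$.

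In the next two proofs, $\zeta$ is a cut-off that equals $1$ near $\bar B_{5/4}$ and is supported in $B_{7/4}$. For $h\in\cS_\omega(B_{7/4})$ we have $\zeta h=\cG[L,\zeta]h$. By \eqref{interior}, restriction therefore identifies $\cS_\omega(B_{7/4})$ with a closed subspace $\cX$ of $\cS_\omega(\Omega_0)$. We denote by $\mathbf p$ the orthogonal projection onto $\cX$.

\subsection{Perfect cloaking -- Proof of Theorem~\ref{thm1}}

Apply Proposition~\ref{prop} to the bounded symmetric forms
\[
K_\omega(h,h')=-W_\zeta(\mathbf ph,h')-W_\zeta(\mathbf ph',h).
\]
Let $Lh=0$ near $\bar B_2$. Since $W_\zeta$ vanishes on $\cX\times\cX$, we have $K_\omega(h,h')=-\la L(\zeta h),h'\ra$. By \eqref{resp}, $\cG P=-\cG L(\zeta h)=-\zeta h$ outside $\bar\Omega$. That is,
\begin{equation}\label{cloak}
E_h=h\ \text{ for }|x|>15/8,\qquad E_h=0\ \text{ for }|x|<9/8 .
\end{equation}
To prove i), take $h=E$. Let $E_c=E_h$ in $B_2$ and $E_c=E$ outside, and set $H_c=(i\omega)^{-1}\curl E_c$. Both fields vanish near $\bar B_1$, so they solve \eqref{maxwell} for every object.

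To prove ii), we subtract the solution from i) and may assume that $J_{\ext}=0$. Let $\theta\in C_c^\infty(B_2\setminus\bar B_1)$ equal $1$ near $\bar\Omega$, and let $h$ be as above. Test the equation of $E_c$ with $\theta E_h$, and test \eqref{sol} with $\theta E_c$. Subtracting gives $W_\theta(E_c,E_h)=0$.

Let $\theta_0$ equal $1$ in $B_{3/2}$ and $\theta$ elsewhere, and set $f=-[L,\theta_0]E_c$. By \eqref{cloak}, the last identity says that $\la f,h\ra=0$. The field $(1-\theta_0)E_c$ is radiating and solves the vacuum equation with source $f$, so it equals $\cG^+f$. Taking for $h$ the columns of $\cG^+(\cdot-x)$ with $|x|>2$, we conclude that $E_c(x)=0$. Hence $H_c=0$ outside $\bar B_2$ as well. \qed

\subsection{Imitation of arbitrary bodies -- Proof of Theorem~\ref{thm2}}

Fix $\omega\in\cF$. For $h$ in the complexification of $\cX$, let $u^h$ be the total field in the presence of the body $(\eps_\omega,\mu_\omega)$, with $u^h-h$ radiating. Let $\theta$ be a cut-off that equals $1$ near $\bar B_1$ and is supported in $B_{9/8}$. Set $P^h=L\big((1-\theta)(u^h-h)\big)$. Then $P^h$ is supported in $B_{9/8}$ and depends boundedly on $h$, and $u^h=h+\cG^+P^h$ outside $B_{9/8}$.

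We have $\cG^+=\cG+(i-c_\omega)\mathcal N$, where $\mathcal N$ is built from the entire kernel $\sin(\omega|x|)/(4\pi|x|)$. Thus, outside $B_{9/8}$,
\[
u^h=g+\cG P^h,\qquad g=h+(i-c_\omega)\mathcal NP^h .
\]
The operator $h\mapsto\mathcal NP^h$ is compact on the complexification of $\cX$. We can therefore choose the real number $c_\omega$ so that $h\mapsto g$ is an isomorphism. Define $K(g,g')=\la P^h,g'\ra$.

The coefficients of the body are symmetric, so $W_\zeta$ vanishes on any two solutions of its equations. By Lemma~\ref{lem-W}, $K$ is symmetric. The coefficients are also real, so the same argument applies to $\overline{u^h}$ and $u^{h'}$. It shows that $K$ is real on real fields.

Apply Proposition~\ref{prop} to the forms $K_\omega=K(\mathbf p\,\cdot,\mathbf p\,\cdot)$, and take $h=E$. The corresponding $g$ solves $Lg=0$ near $\bar B_2$. By \eqref{resp}, $E_g=g+\cG P^h=u^h$ for $|x|>15/8$. Extending $E_g$ by $u^h$ gives the required solution.

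If $u$ is the difference of two radiating finite energy solutions, test its equation with $\bar u$ times a radial cut-off. The imaginary part shows that its flux through large spheres is zero. By Rellich's lemma, $u=0$ outside $\bar B_2$. \qed

\section{Optimality of the set of frequencies}\label{sec-opt}

We prove Theorem~\ref{thm3}, with $\chi=\eps-1$. The form $\int|\curl\varphi|^2$ on $\mathcal W$ is closed and densely defined in $L^2(\eps\,dx)$. Let $A_\eps\ge0$ be its self-adjoint operator, and write $\la u,v\ra_\eps=\int\eps\,u\cdot v$.

Choose a real $J\in C_c^\infty(\R^3\setminus\bar B_2)^3$ such that $(A_1+1)^{-1}J$ does not vanish identically in $B_2$; an approximate point dipole will do. For $z\notin[0,\infty)$, set
\[
\mathcal R_z=(A_\eps-z)^{-1},\qquad Z_\eps(z)=\la\mathcal R_zJ,J\ra,\qquad u_z=(A_1-z)^{-1}J .
\]

Let $\omega$ be one of the given frequencies, and let $z=\omega^2+iy$ with $y\downarrow0$. Set $u=\cG_\omega^+J$. By the explicit form of the kernel, $u_z-u=O(y)$ uniformly on $\bar B_2$. By hypothesis, the medium has a solution $u+w$ with source $J_{\ext}=J/(i\omega)$, where $w\in\mathcal W$ is supported in $\bar B_2$.

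Set $v=u_z+w\in\mathcal W$. Comparing the weak equations of $u_z$, $u$, and $u+w$, we find that
\[
v=\mathcal R_z(J+f),\qquad\eps f=-\chi(zu_z-\omega^2u)-iy\,\eps w .
\]
The field $f$ is supported in $\bar B_2$, and $\|f\|_{L^2(\eps dx)}=O(y)$. Also $\la v,J\ra=Z_1(z)$, because $w=0$ on $\supp J$. Since $\mathcal R_z$ is symmetric for $\la\cdot,\cdot\ra_\eps$ and has norm at most $1/y$,
\[
Z_\eps(z)-Z_1(z)=-\la f,\mathcal R_zJ\ra_\eps=-\la f,v\ra_\eps+\la f,\mathcal R_zf\ra_\eps=O(y).
\]

The functions $Z_\eps$ and $Z_1$ have positive imaginary part in the upper half-plane, so their difference is of bounded type. A function of bounded type whose boundary values vanish on a set of positive measure is identically zero (see, e.g., \cite{Koosis}). By analytic continuation, $Z_\eps(-1)=Z_1(-1)$. On the other hand,
\[
Z_\eps(-1)=\max_{\varphi\in\mathcal W}\Big(2\la J,\varphi\ra-\int\big(|\curl\varphi|^2+|\varphi|^2\big)-\int\chi|\varphi|^2\Big),
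\]
where the maximum is over real fields. Equality with $Z_1(-1)$ forces the maximizer to be $u_{-1}$ and to satisfy $\chi|u_{-1}|^2=0$. The field $u_{-1}$ is real analytic in $B_2$ and not identically zero there. Hence $\chi=0$ almost everywhere. \qed

\end{document}
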